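\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in, centering]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}

\title[Maximal averages over convex hypersurfaces]{Sparse Bounds for Convex Hypersurfaces and the Iosevich--Sawyer--Seeger Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal function over the dilates of a smooth convex hypersurface of multitype $(a_1,\dots,a_{d-1})$ in $\R^d$, $d\geq 3$, is bounded on $L^p$ for $p>\max_k k/(k-1+\sum_{j\geq k}1/a_j)$. This was conjectured in 1999 by Iosevich, Sawyer and Seeger, who proved the case $d=3$. The exponent is optimal for every multitype. We deduce the result from a sparse bound. The main step is an estimate for the moments of the volumes of caps, which we prove by slicing the hypersurface.
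\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma\subset\R^d$, $d\geq 3$, be a smooth hypersurface which is convex, meaning that it is locally the graph of a convex function. This article is about the maximal function
\[
\cM f(x)=\sup_{t>0}|\cA_tf(x)|,\qquad \cA_tf(x)=\int_\Sigma f(x-ty)\chi(y)\,d\sigma(y),
\]
where $\sigma$ is surface measure and $\chi\in C_c^\infty(\Sigma)$ is nonnegative.

We will obtain $L^p$ bounds for $\cM$ from a stronger inequality. Write $\langle f\rangle_{Q,p}=(|Q|^{-1}\int_Q|f|^p)^{1/p}$. A family $\mathcal S$ of cubes is \emph{sparse} if its members $Q$ contain pairwise disjoint sets of measure at least $c_d|Q|$. We say that $\cM$ has a $(p,q')$ \emph{sparse bound} if for all bounded, compactly supported Borel functions $f,g$ there is a sparse family $\mathcal S$ with
\[
|\langle \cM f,g\rangle|\lesssim\sum_{Q\in\mathcal S}|Q|\langle f\rangle_{Q,p}\langle g\rangle_{Q,q'}.
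\]

The admissible exponents depend on how flat $\Sigma$ is. For $y\in\Sigma$ and an integer $\ell\geq2$, convexity implies that the tangent vectors $v$ with $\operatorname{dist}(y+tv,\Sigma)=O(|t|^\ell)$ form a vector space $V_\ell$. The point $y$ is of \emph{finite line type} if $V_\ell=\{0\}$ for some $\ell$. Its \emph{multitype} is then the sequence of even integers $2\leq a_1\leq\dots\leq a_{d-1}$ determined by
\begin{equation}\label{multitype}
\dim V_\ell=\#\{j: a_j\geq \ell\}.
\end{equation}
We compare multitypes entry by entry, and we set
\[
\nu_k=\sum_{j=k}^{d-1}\frac1{a_j}\quad(\nu_d=0),\qquad p(a)=\max_{1\leq k\leq d}\frac{k}{k-1+\nu_k}.
\]

Stein \cite{Stein} proved that the spherical maximal function is bounded exactly for $p>d/(d-1)$, and Greenleaf \cite{Greenleaf} extended the bound to nonvanishing Gaussian curvature. For convex hypersurfaces of finite line type, Bruna, Nagel and Wainger \cite{BNW} bounded the Fourier transform of $\chi\sigma$ by the volumes of caps. Nagel, Seeger and Wainger \cite{NSW} gave a sufficient condition for the boundedness of $\cM$ in terms of moments of these volumes. They obtained the range $p>p(a)$ for the model surfaces
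\begin{equation}\label{model}
y_d=1+y_1^{a_1}+\dots+y_{d-1}^{a_{d-1}}.
\end{equation}
Iosevich and Sawyer \cite{IS} settled the range $p>2$ for all convex hypersurfaces of finite line type. Iosevich, Sawyer and Seeger \cite{ISS} then conjectured that the models are the worst case: near any point of multitype $a$, the operator $\cM$ should be bounded for all $p>p(a)$. They proved this for $d=3$ and obtained partial results in higher dimensions.

Later work has mostly addressed hypersurfaces that need not be convex. For $p>2$ we mention \cite{IKM} in $\R^3$ and \cite{Oh} in all dimensions. For $p\leq 2$ there are refined results in $\R^3$, see \cite{BDIM,BLMW}. Sparse bounds were proved by Lacey \cite{Lacey} for the sphere, and by Li, Wang and Zhai \cite{LWZ} for certain degenerate curves and surfaces. As far as we know, the conjecture of \cite{ISS} has remained open in every dimension $d\geq4$.

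We prove the conjecture in the following stronger form.

\begin{thm}\label{main}
Let $d\geq3$, let $2\le a_1\leq\dots\leq a_{d-1}$ be integers, and suppose that $\Sigma$ has multitype at most $a$ at every point of $\operatorname{supp}\chi$. Then $\cM$ is bounded on $L^p(\R^d)$ for all $p>p(a)$. Moreover, $\cM$ has a $(p,q')$ sparse bound whenever $(\frac1p,\frac1q)$ lies in
\[
\mathcal R(a)=\left\{\left(\frac1p,\frac1q\right): 1<p\leq q<\infty,\ \frac1p<\kappa(p,q)\right\},
\]
where
\[
\kappa(p,q)=\min_{1\leq k\leq d}\left[(k-1)\min\left\{\frac1{p'},\frac1q\right\}+\nu_k\left(\frac1{p'}+\frac1q\right)\right].
\]
\end{thm}

The multitype is upper semicontinuous (Lemma \ref{schulz}). Thus the hypothesis holds whenever $\chi$ is supported close to a point of multitype $a$, which is the setting of the conjecture.

For $a=(M,\dots,M)$, the quotients defining $p(a)$ equal $M/(M-1+\frac{d-M}{k})$, which is monotone in $k$. This gives a simple special case.

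\begin{cor}\label{cor}
If no tangent line has contact of order greater than $M$ with $\Sigma$, then $\cM$ is bounded on $L^p$ for $p>\max\{d,M\}/(d-1)$.
\end{cor}

In particular, contact of order up to $d$ costs nothing compared with the sphere. By contrast, for $a=(d,\dots,d)$ the classical criterion based on Fourier decay \cite{Greenleaf,RdF} requires $p>1+\frac1{2\nu_1}$, which exceeds $\frac32$ in every dimension.

\begin{rem}
On the surfaces \eqref{model}, the exponent $p(a)$ cannot be lowered, and the part of $\mathcal R(a)$ with $p<q\leq p'$ is sharp up to its boundary. We make no claim of sharpness for $q>p'$, where Lacey's region for the sphere is larger, and we do not treat endpoints. By \cite{BFP}, a $(p,q')$ sparse bound also gives boundedness on $L^r(w)$ for $p<r<q$ and $w\in A_{r/p}\cap RH_{(q/r)'}$.
\end{rem}

\subsection*{Novelty of the proof}
The route through continuity estimates and sparse bounds follows the work of Borges, Foster, Ou, Pipher and Zhou \cite{BFOPZ} on the bilinear spherical maximal function, which builds on \cite{JL,Lacey}. They slice a sphere into spheres of lower dimension, sort the degenerate slices into dyadic classes and rescale them. This yields a continuity $L^p$ improving estimate at a single scale, from which sparse bounds and then Lebesgue bounds follow.

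For a general convex hypersurface, our estimate for the caps also involves a form of slicing. If the graph of $\psi$ is curved in the $x_1$ direction, we slice it along the level sets of $\partial_1\psi$. After a projection, each slice is a convex graph in one dimension less, with multitype at most $(a_2,\dots,a_{d-1})$, and each cap is controlled by a cap of a slice. If no direction is curved, we decompose dyadically and rescale.

The difficulty is that the slices are arbitrary convex perturbations of the central one. The induction therefore needs an estimate that is stable under perturbation, although a flat point may move, split or disappear, and its flat directions may turn. We measure a perturbation by its Taylor coefficients of low weight and rescale at that size. This device goes back to Karpushkin's work on the stability of oscillatory integrals \cite{Karp}. The new point is to minimize the size first over translations and over the shears that move the flat directions. Convexity then forces the multitype of the rescaled limit to drop at every point that matters, which closes the induction in all dimensions.

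\subsection*{Plan of the article}
Section \ref{sec:cont} proves the continuity estimate, assuming a bound for caps. That bound is proved in Section \ref{sec:slice}. Section \ref{sec:sparse} derives Theorem \ref{main}, and Section \ref{sec:sharp} contains the examples. We write $\BB(x,r)$ for Euclidean balls and $\BB=\BB(0,1)$.

\section{Continuity estimates}\label{sec:cont}
Let $\tilde\cM f=\sup_{1\leq t\leq2}|\cA_tf|$ and $\tau_hf=f(\cdot-h)$.

\begin{prop}\label{cont}
Under the hypotheses of Theorem \ref{main}, let $(\frac1p,\frac1q)\in\mathcal R(a)$. There is $\eta>0$ such that for all $h\in\R^d$,
\[
\|\tilde\cM f\|_q\lesssim\|f\|_p,\qquad \|\tilde\cM(f-\tau_hf)\|_q\lesssim|h|^\eta\|f\|_p.
\]
\end{prop}

It suffices to prove this for Schwartz functions. Indeed, since $\chi\geq0$, monotone convergence extends the first bound to nonnegative lower semicontinuous functions. Any Borel function in $L^p$ differs from a Schwartz function by an error that is dominated by such a function of small norm. Hence both bounds extend to Borel functions, and changing $f$ on a null set changes $\cM f$ only on a null set.

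Let $P_\lambda$, $\lambda=1,2,4,\dots$, be radial Littlewood--Paley operators with sum the identity. For $\lambda\geq2$ the multiplier of $P_\lambda$ is supported in $\lambda/2\leq|\cdot|\leq2\lambda$.

\begin{lem}\label{freq}
Let $\chi\in C_c^\infty(\Sigma)$, of any sign, be supported where the multitype is at most $a$. For $1<p\leq q<\infty$ and $\ep>0$,
\[
\|\cA_1P_\lambda f\|_q\lesssim\lambda^{\frac1p-\frac1q-\kappa(p,q)+\ep}\|f\|_p.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{cont} assuming Lemma \ref{freq}]
Put $F(x,t)=\cA_tP_\lambda f(x)$. By scaling, for $1\leq t\leq2$,
\[
\|F(\cdot,t)\|_q+\lambda^{-1}\|\partial_tF(\cdot,t)\|_q\lesssim\lambda^{\frac1p-\frac1q-\kappa(p,q)+\ep}\|P_\lambda f\|_p.
\]
For the second term we have applied the lemma to the densities $y_j\chi$ and the functions $\partial_jP_\lambda f$. Since $\sup_t|F|^q\leq\int_1^2(|F|^q+q|F|^{q-1}|\partial_tF|)\,dt$, H\"older's inequality gives
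\[
\|\tilde\cM P_\lambda f\|_q\lesssim\lambda^{\frac1p-\kappa(p,q)+\ep}\|P_\lambda f\|_p\leq\lambda^{-2\eta}\|P_\lambda f\|_p
\]
if $\ep$ and $\eta\in(0,1)$ are small. Now sum in $\lambda$. For the second bound use in addition $\|P_\lambda(f-\tau_hf)\|_p\lesssim(\lambda|h|)^\eta\|f\|_p$.
\end{proof}

To prove the lemma we need some notation. For a smooth convex function $\psi$ on an open convex subset of $\R^m$, let
\[
D_\psi(x,y)=\psi(y)-\psi(x)-\nabla\psi(x)\cdot(y-x),\qquad B_\psi(x,\delta)=\{y:D_\psi(x,y)<\delta\}.
\]
The sets $B_\psi(x,\delta)$ are the \emph{caps}. By convexity,
\begin{equation}\label{dil}
B_\psi(x,t\delta)-x\subset t\,(B_\psi(x,\delta)-x),\qquad t\geq1.
\end{equation}
The multitype of $\psi$ at $x$ is that of its graph. It is given by \eqref{multitype} with
\[
V_\ell(x)=\{v: D_\psi(x,x+tv)=O(|t|^\ell)\}.
\]
For $a=(a_1,\dots,a_m)$ and $1\leq s<\infty$, put $\nu_k=\sum_{j\geq k}1/a_j$, $|a|=\sum_j a_j$ and
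\[
\gamma_s(a)=\min_{1\leq k\leq m+1}\left[s\nu_k+\frac{(s-1)(k-1)}2\right],\qquad L(\delta)=1+\log\frac1\delta .
\]
The following geometric estimate is proved in Section \ref{sec:slice}.

\begin{thm}\label{caps}
If $\psi$ has multitype at most $a$ on a compact set $K$, and $1\leq s<\infty$, then
\[
\int_K|B_\psi(x,\delta)|^{s-1}\,dx\lesssim\delta^{\gamma_s(a)}L(\delta)^{|a|},\qquad0<\delta\leq1.
\]
\end{thm}

The geometry of caps used next is due to \cite{BNW}, and the use of their moments for $L^p$ bounds is due to \cite{NSW}. We give the details, since we need a frequency localized statement.

\begin{proof}[Proof of Lemma \ref{freq} assuming Theorem \ref{caps}]
By Bernstein's inequality we may assume that $\delta=1/\lambda$ is small. Let $m=d-1$ and $M=a_m$. After a partition of unity and a rigid motion, $\cA_1f=\mu*f$, where
\[
\int F\,d\mu=\int F(x,\psi(x))\chi(x)\,dx,\qquad \chi\in C_c^\infty(U),\quad U=\BB(0,\rho)\subset\R^m.
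\]
We take $\rho$ so small that on $100U$ the function $\psi$ is convex, has multitype at most $a$, and satisfies $|\nabla\psi|\leq\frac12$. We drop the subscript $\psi$.

\textit{Step 1: geometry.} For $x,x+v\in100U$ and $\rho$ small,
\begin{equation}\label{taylor}
|v|^M\lesssim D(x,x+v)\sim\sum_{k=2}^M|(v\cdot\nabla)^k\psi(x)|\lesssim|v|^2.
\end{equation}
Indeed, the sum is $\gtrsim|v|^M$ by finite type. It is comparable to the supremum norm on $[0,1]$ of the Taylor polynomial of degree $M$ of the increasing function $t\mapsto D(x,x+tv)$, and the remainder is $O(|v|^{M+1})$.

For $x,y,z\in3U$ we also have
\begin{equation}\label{quasi}
D(y,z)\lesssim D(x,y)+D(x,z).
\end{equation}
To see this, put $H=D(x,\cdot)\geq0$. By convexity,
\[
D(y,z)=H(z)-H(y)+\nabla H(y)\cdot(y-z)\leq H(z)+H(2y-z).
\]
The point $2y-z$ is the midpoint of $x+4(y-x)$ and $x-2(z-x)$, so \eqref{taylor} gives \eqref{quasi}. Taking $z=x$ shows that $D(x,y)\sim D(y,x)$.

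Choose a maximal disjoint family of caps $B_i=B(x_i,\delta)$ with $x_i\in U$. By \eqref{dil}, \eqref{taylor} and John's lemma, there are matrices $A_i$ with
\[
x_i+A_i\BB\subset B_i\subset x_i+CA_i\BB,\qquad\|A_i\|\lesssim\delta^{1/M},\quad\|A_i^{-1}\|\lesssim\delta^{-1/2}.
\]
If $D(x_j,x_i)\leq R\delta$ with $R\geq1$, then \eqref{quasi} gives $B_i\subset B(x_j,CR\delta)\cap3U\subset B(x_i,C'R\delta)$. By \eqref{dil}, $B_i$ therefore fills a fraction $\gtrsim R^{-m}$ of the middle set. Hence
\begin{equation}\label{count}
\#\{i:D(x_j,x_i)\leq R\delta\}\lesssim R^m.
\end{equation}
The same inclusions give $\|A_j^{-1}A_i\|\lesssim1$ when $R\sim1$.

By maximality and \eqref{quasi}, the ellipsoids $x_i+C_1A_i\BB$ cover $U$ for some $C_1$. Take a smooth $\zeta\geq0$ that equals $1$ on $C_1\BB$ and is supported in $2C_1\BB$. Put $\zeta_i(x)=\zeta(A_i^{-1}(x-x_i))$, which is supported in $B(x_i,C\delta)$ by \eqref{taylor}. Put $\chi_i=\chi\zeta_i/\sum_j\zeta_j$, and let $\mu=\sum_i\mu_i$ be the corresponding decomposition. The functions
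\[
v\mapsto\chi_i(x_i+A_iv),\qquad v\mapsto\delta^{-1}D(x_i,x_i+A_iv)
\]
have derivatives of each order bounded on $2C_1\BB$, uniformly in $i$ and $\delta$. For the first function this follows from the previous paragraph. For the second, the derivatives of order at most $M$ at the origin are bounded by \eqref{taylor}. Those of higher order are bounded everywhere because $\|A_i\|\lesssim\delta^{1/M}$.

\textit{Step 2: orthogonality.} We claim that for $(\xi,\tau)\in\R^m\times\R$,
\begin{equation}\label{orth}
\sum_i|B_i|^{-1}|\widehat{\mu_i}(\xi,\tau)|\lesssim1\qquad\text{if }\ \lambda/2\leq|(\xi,\tau)|\leq2\lambda.
\end{equation}
Substituting $x=x_i+A_iv$ and integrating by parts, we get for every $N$
\[
|\widehat{\mu_i}(\xi,\tau)|\lesssim_N|B_i|(1+w_i)^{-N},\qquad w_i=|A_i^T(\xi+\tau\nabla\psi(x_i))|.
\]
If $|\tau|\leq\lambda/4$, then $w_i\gtrsim\lambda^{1/2}$ for each of the $O(\lambda^{m/2})$ indices, and \eqref{orth} follows.

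Let $|\tau|>\lambda/4$ and $R\geq1$. Suppose that $w_i,w_j\leq R$ and $\Lambda:=\lambda D(x_i,x_j)\geq1$. Put $v=x_j-x_i$. By \eqref{taylor} we have $x_i+c\Lambda^{-1/2}v\in B_i$, so $|A_i^{-1}v|\lesssim\Lambda^{1/2}$, and likewise $|A_j^{-1}v|\lesssim\Lambda^{1/2}$. Consequently
\[
\Lambda\leq\lambda\big(D(x_i,x_j)+D(x_j,x_i)\big)=\lambda\big(\nabla\psi(x_j)-\nabla\psi(x_i)\big)\cdot v\lesssim R\Lambda^{1/2}.
\]
Thus $\Lambda\lesssim R^2$. By \eqref{count} there are $O(R^{2m})$ indices with $w_i\leq R$, which proves \eqref{orth}.

\textit{Step 3: interpolation.} Consider the bilinear map
\[
(c,f)\mapsto\sum_ic_i|B_i|^{-1}\mu_i*P_\lambda f.
\]
It maps $\ell^1\times L^1\to L^1$ and $\ell^1\times L^\infty\to L^\infty$ with norm $O(1)$. By \eqref{orth} it also maps $\ell^\infty\times L^2\to L^2$ with norm $O(1)$. Complex interpolation gives the same for $\ell^s\times L^r\to L^r$, where $\frac1s=|1-\frac2r|$.

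Take $c_i=|B_i|$. Since $|B(x,\delta)|\sim|B_i|$ for $x\in B_i$, Theorem \ref{caps} yields
\[
\|c\|_{\ell^s}\lesssim\Big(\int_{2U}|B(x,\delta)|^{s-1}dx\Big)^{1/s}\lesssim\lambda^{-\gamma_s(a)/s+\ep}.
\]
We have $\frac12(1-\frac1s)=\min\{\frac1r,\frac1{r'}\}$, so $\gamma_s(a)/s=\kappa(r,r)$. For $r=2$ we use $\|c\|_{\ell^\infty}\leq\|c\|_{\ell^s}$ with $s$ large. Therefore
\[
\|\mu*P_\lambda f\|_r\lesssim\lambda^{-\kappa(r,r)+\ep}\|f\|_r,\qquad 1<r<\infty.
\]
Also $\|\mu*P_\lambda f\|_\infty\lesssim\lambda\|f\|_1$, since $|\mu|(\BB(y,t))\lesssim t^{d-1}$. Let $\theta=\frac1p-\frac1q$ and define $r$ by $\frac{1-\theta}r=\frac1q$. Then $\frac{1-\theta}{r'}=\frac1{p'}$, so $(1-\theta)\kappa(r,r)=\kappa(p,q)$. Interpolating the last two estimates proves the lemma.
\end{proof}

\section{Slicing and the volume of caps}\label{sec:slice}
For a multitype $a=(a_1,\dots,a_m)$ we write
\[
\rho_\ep v=(\ep^{1/a_j}v_j)_j,\quad \psi_\ep=\ep^{-1}\psi\circ\rho_\ep,\quad |\alpha|_a=\sum_j\frac{\alpha_j}{a_j},\quad W_\ell=\operatorname{span}\{e_j:a_j<\ell\}.
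\]
Suppose that $\psi$ has multitype $a$ at $0$. We call $\psi$ \emph{normalized} if $\psi(0)=0$, $\nabla\psi(0)=0$, and $e_j\in V_{a_j}(0)$ for all $j$. Counting dimensions then gives $V_\ell(0)=\operatorname{span}\{e_j:a_j\geq\ell\}$. We can normalize at any point of finite line type by an affine change of variables and the subtraction of an affine function. The following lemma is essentially due to Schulz \cite{Schulz}.

\begin{lem}\label{schulz}
Let $\psi$ be normalized, with multitype $a$ at $0$.
\begin{enumerate}
\item[(i)] We have $\partial^\alpha\psi(0)=0$ if $|\alpha|_a<1$. As $\ep\to0$, the functions $\psi_\ep$ converge in $C^\infty_{\rm loc}(\R^m)$ to a polynomial $P$ with $P\circ\rho_\ep=\ep P$.
\item[(ii)] For $v\neq0$ we have $P(v)\sim\sum|v_j|^{a_j}$ and $\nabla^2P(v)\neq0$. The same holds for $\psi$ when $v\neq0$ is small.
\item[(iii)] The multitype of $\psi$ is at most $a$ near $0$.
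\end{enumerate}
\end{lem}

\begin{proof}
By convexity, $0\leq\psi(v)\leq\frac1m\sum\psi(mv_je_j)\lesssim\sum|v_j|^{a_j}$ near $0$. So $\psi_\ep(v)$ stays bounded as $\ep\to0$, and (i) follows from Taylor's formula.

The polynomial $P$ is convex and nonnegative. If $P(v)=0$, it vanishes on the segment $[0,v]$ and hence on the line $\R v$. Its zero set is thus a subspace. This subspace is invariant under $\rho_\ep$, so if it is nontrivial it contains a nonzero $v\in\operatorname{span}\{e_j:a_j=\ell\}$ for some $\ell$. But $P(v)$ is then the coefficient of $t^\ell$ in $\psi(tv)$, so $v\in V_{\ell+1}(0)$, which is false. Hence $P>0$ away from $0$. By Euler's identity, $\nabla^2P(v)=0$ implies $\nabla P(v)=0$ and then $P(v)=0$. This proves (ii) for $P$. The assertion for $\psi$ follows from convergence on the boundary of $[-1,1]^m$.

Finally, $V_\ell(x)\cap W_\ell=\{0\}$ means that $\sum_{2\leq k<\ell}|(v\cdot\nabla)^k\psi(x)|>0$ for all unit vectors $v\in W_\ell$. This is an open condition on $x$, and (iii) follows by counting dimensions.
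\end{proof}

Fix $1\leq s<\infty$ and write $\gamma=\gamma_s$. Set
\[
J(\psi,K,\delta)=\int_K|B_\psi(x,\delta)|^{s-1}dx,\qquad\omega_a(\delta)=\delta^{\gamma(a)}L(\delta)^{|a|}.
\]
Directly from the definition of $\gamma$,
\begin{equation}\label{gamma}
\gamma(a)\leq s\nu_1,\qquad\gamma(a)\leq\gamma(a')\ \text{ if }a'\leq a,\qquad\gamma((2,a''))\leq\tfrac{s-1}2+\gamma(a'').
\end{equation}
The statement we prove by induction is the following. All functions in it are smooth and convex, on open convex domains which may depend on $n$.

\begin{prop}\label{stable}
Suppose that $\psi$ has multitype $a$ at $x_0$, and that $\psi_n\to\psi$ in $C^\infty$ on a neighborhood of $x_0$. If $r_n\to0$ and $0<\delta_n\leq1$, then
\[
J(\psi_n,\BB(x_0,r_n),\delta_n)=O(\omega_a(\delta_n))\qquad\text{as }n\to\infty.
\]
\end{prop}

We make three observations before the proof.

(A) To prove such a bound we may pass to subsequences, since a sequence is bounded if each subsequence has a bounded subsequence. Also, a bound that holds along every sequence of auxiliary parameters holds uniformly in them, as one sees by choosing a nearly worst parameter for each $n$.

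(B) Suppose that $\psi_n\to\psi$ near a compact set $K$. Suppose also that the proposition is known for every multitype $a'$ of $\psi$ on $K$, and that $\omega_{a'}\leq\omega$ for all of them. Then
\[
J(\psi_n,K,\delta_n)=O(\omega(\delta_n)).
\]
Indeed, for each $x\in K$ this bound holds on some fixed ball about $x$. Otherwise there would be $n_1<n_2<\cdots$ with $J(\psi_{n_i},\BB(x,1/i),\delta_{n_i})>i\,\omega(\delta_{n_i})$, contrary to the proposition. Finitely many such balls cover $K$. Taking $\psi_n=\psi$, we see that \emph{Proposition \ref{stable} implies Theorem \ref{caps}}.

(C) Suppose that $\psi_n\to\psi$ near a compact set $K$ on which $\psi$ has finite line type. For small fixed $r>0$ there is $c\in(0,1]$ such that $D_{\psi_n}(x,y)\geq c$ for $x\in K$, $|y-x|=r$ and large $n$. Then $B_{\psi_n}(x,c\delta)\subset\BB(x,r)$ for $\delta\leq1$, and \eqref{dil} gives
\begin{equation}\label{local}
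|B_{\psi_n}(x,\delta)|\lesssim|B_{\psi_n}(x,\delta)\cap\BB(x,r)|\lesssim1,\qquad x\in K,\ 0<\delta\leq1.
\end{equation}

\begin{proof}[Proof of Proposition \ref{stable}]
We induct on $|a|$, treating all dimensions together. For $m=0$ we give the point $\R^0$ measure one, and both sides equal $1$. Now let $m\geq1$. We may assume that $x_0=0$, that $\psi$ is normalized, and that $\psi_n(0)=0$ and $\nabla\psi_n(0)=0$. By (A) and (C) we may also assume that $\delta_n\to0$.

\medskip
\noindent\textbf{Case 1: $a_1=2$.} Write $x=(x_1,z)$ and $a=(2,a'')$. Choose a small box $\Omega=I\times\Omega''$ about $0$ and $u_0>0$ such that, for large $n$, we have $\partial_1^2\psi_n\sim1$ on $\Omega$ and the equation
\[
\partial_1\psi_n(x_1,z)=u
\]
has a solution $x_1=X_n(u,z)\in I$ for all $|u|<u_0$ and $z\in\Omega''$. The solution is unique. Define the slices by the partial Legendre transform
\[
\psi_n^u(z)=\min_{x_1\in I}\big(\psi_n(x_1,z)-ux_1\big)=\psi_n(X_n(u,z),z)-uX_n(u,z),
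\]
and define $\psi^u$ in the same way. The first formula shows that the slices are convex. The second, together with the implicit function theorem, shows that they are smooth and that $\psi_n^{u_n}\to\psi^0$ in $C^\infty$ near $0$ whenever $u_n\to0$. By Lemma \ref{schulz}(ii), $\psi^0(z)\sim\sum_{j\geq2}|z_j|^{a_j}$. So $\psi^0$ has multitype $a''$ at $0$.

Let $x=(X_n(u,z),z)$ and $y=(y_1,w)\in\Omega$. Since $\nabla\psi_n^u(z)=\nabla_z\psi_n(x)$,
\begin{align*}
D_{\psi_n}(x,y)&=D_{\psi_n^u}(z,w)+\big[\psi_n(y)-uy_1-\psi_n^u(w)\big]\\
&\geq D_{\psi_n^u}(z,w)+c|y_1-X_n(u,w)|^2.
\end{align*}
Fubini's theorem and \eqref{local} now give, for $x$ near $0$,
\[
|B_{\psi_n}(x,\delta)|\lesssim\delta^{1/2}|B_{\psi_n^u}(z,\delta)|.
\]
The change of variables $(x_1,z)\mapsto(u,z)$ has Jacobian $\sim1$, and $|u|\leq Cr_n$ on $\BB(0,r_n)$. By the induction hypothesis and (A),
\[
J(\psi_n,\BB(0,r_n),\delta_n)\lesssim\delta_n^{\frac{s-1}2}\sup_{|u|\leq Cr_n}J(\psi_n^u,\BB(0,r_n),\delta_n)\lesssim\delta_n^{\frac{s-1}2}\omega_{a''}(\delta_n).
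\]
The last expression is at most $\omega_a(\delta_n)$, by \eqref{gamma}.

\medskip
\noindent\textbf{Case 2: $a_1>2$.} Let $\mathcal I=\{\alpha:|\alpha|\geq2,\ |\alpha|_a<1\}$. In this case $\mathcal I$ contains every $\alpha$ with $|\alpha|=2$. Define
\[
N(F)=\max_{\alpha\in\mathcal I}|\partial^\alpha F(0)|^{1/(1-|\alpha|_a)},\qquad\text{so that}\qquad N(F_\ep)=\ep^{-1}N(F).
\]
Let $G$ be the group of affine maps $Tv=x+Av$ with $Ae_j-e_j\in W_{a_j}$ for all $j$. These maps preserve volume. The off-diagonal entry $A_{ij}$ vanishes unless $a_i<a_j$, and conjugation by $\rho_\ep$ multiplies it by $\ep^{1/a_i-1/a_j}$. Hence, for each $T\in G$,
\begin{equation}\label{contract}
\rho_\ep T\rho_\ep^{-1}\in G,\qquad\rho_\ep T\rho_\ep^{-1}\to\mathrm{id}\quad\text{as }\ep\to0.
\end{equation}

\textit{Step 1: choice of coordinates.} In a small compact neighborhood $\mathcal K\subset G$ of the identity, the only solution of $N(\psi\circ T)=0$ is $T=\mathrm{id}$. Indeed, the identity is a solution by Lemma \ref{schulz}(i). Any solution $Tv=x+Av$ satisfies $\nabla^2\psi(x)=0$, so $x=0$ by Lemma \ref{schulz}(ii). It also satisfies $Ae_j\in V_{a_j}(0)$, so $Ae_j-e_j\in V_{a_j}(0)\cap W_{a_j}=\{0\}$.

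Let $T_n$ minimize $N(\psi_n\circ T)$ over $\mathcal K$, and call the minimum $\beta_n$. Then $\beta_n\leq N(\psi_n)\to0$, and therefore $T_n\to\mathrm{id}$. Replace $\psi_n$ by $\psi_n\circ T_n$ minus its affine part at $0$. The new functions still converge to $\psi$, and $T_n^{-1}\BB(0,r_n)$ lies in a ball about $0$ of radius $o(1)$. Since caps transform with the affine map, we may assume that
\begin{equation}\label{minimal}
\beta_n=N(\psi_n)\leq N(\psi_n\circ T)
\end{equation}
for all large $n$ and all $T$ in a fixed neighborhood of the identity in $G$.

\textit{Step 2: the multitype drops.} Let $\ep_n>0$ be any sequence with $\beta_n\leq\ep_n\to0$, and put $F_n=(\psi_n)_{\ep_n}$. Then $\partial^\alpha F_n=\ep_n^{|\alpha|_a-1}(\partial^\alpha\psi_n)\circ\rho_{\ep_n}$ and $N(F_n)\leq1$. By Taylor's formula, a subsequence of $F_n$ converges in $C^\infty_{\rm loc}(\R^m)$ to a convex polynomial
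\[
F=P+\sum_{\alpha\in\mathcal I}c_\alpha v^\alpha,\qquad N(F)=\lim\frac{\beta_n}{\ep_n}.
\]
We claim that
\begin{equation}\label{drop}
\parbox{0.82\textwidth}{the multitype of $F$ at any point $x$ is at most $a$, and it can equal $a$ only if $N(F)=0$ and $x=0$.}
\end{equation}

By Lemma \ref{schulz}(ii), $F(v)\gtrsim\sum|v_j|^{a_j}$ for large $v$, so $F$ is not affine on any line. On a line parallel to $W_\ell$ it has degree less than $\ell$. So for $0\neq v\in W_\ell$, the function $t\mapsto D_F(x,x+tv)$ is a nonzero polynomial of degree less than $\ell$. The spaces $V_\ell(x)$ of $F$ therefore satisfy $V_\ell(x)\cap W_\ell=\{0\}$, which proves the first assertion.

Suppose that the multitype at $x$ equals $a$. Then $V_\ell(x)\oplus W_\ell=\R^m$ for every $\ell$. Let $Ae_j$ be the component of $e_j$ in $V_{a_j}(x)$ along $W_{a_j}$, and put $Tv=x+Av$. Then $T\in G$, and $F\circ T$ minus its affine part is normalized. By Lemma \ref{schulz}(i), $N(F\circ T)=0$. On the other hand, \eqref{contract} and \eqref{minimal} show that for large $n$
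\[
N(F_n\circ T)=\ep_n^{-1}N\big(\psi_n\circ\rho_{\ep_n}T\rho_{\ep_n}^{-1}\big)\geq\frac{\beta_n}{\ep_n}.
\]
Letting $n\to\infty$ gives $N(F)=0$, so $F=P$. Now $N(P\circ T)=0$ implies $\nabla^2P(x)=0$, and hence $x=0$. This proves \eqref{drop}.

Let $K$ be compact, and suppose that either $0\notin K$ or $\ep_n=\beta_n$ for all $n$. By \eqref{drop}, every multitype $a'$ of $F$ on $K$ satisfies $a'\leq a$ and $|a'|<|a|$. If also $\ep_n\geq\delta_n$, then the induction hypothesis, (A), (B) and \eqref{gamma} give
\[
J(F_n,K,\delta_n/\ep_n)\lesssim(\delta_n/\ep_n)^{\gamma(a)}L(\delta_n)^{|a|-1}.
\]
Since $\det\rho_\ep=\ep^{\nu_1}$ and $\gamma(a)\leq s\nu_1$, undoing the dilation yields
\begin{equation}\label{piece}
J(\psi_n,\rho_{\ep_n}K,\delta_n)=\ep_n^{s\nu_1}J(F_n,K,\delta_n/\ep_n)\lesssim\delta_n^{\gamma(a)}L(\delta_n)^{|a|-1}.
\end{equation}
The bound \eqref{piece} also holds for every compact $K$ when $\ep_n=\delta_n\geq\beta_n$, because $J(F_n,K,1)\lesssim1$ by (C).

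\textit{Step 3: summation.} Put $E=[-1,1]^m$ and $\theta_n=\max\{\beta_n,\delta_n\}$. Choose $R_n\to0$ with $\BB(0,r_n)\subset\rho_{R_n}E$. This ball is covered by $\rho_{\theta_n}E$ and the sets
\[
\rho_\ep\big(\overline{E\setminus\rho_{1/2}E}\big),\qquad\ep=2^i\theta_n\leq2R_n,\quad i\geq1.
\]
There are $O(L(\delta_n))$ sets of the latter kind. By (A), the bound \eqref{piece} holds uniformly for them. After passing to a subsequence, either $\theta_n=\beta_n$ for all $n$ or $\theta_n=\delta_n$ for all $n$. In both cases \eqref{piece} applies to $\rho_{\theta_n}E$. The total is $O(\omega_a(\delta_n))$, which completes the induction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:sparse}
The passage from continuity estimates to sparse bounds is Lacey's argument \cite{Lacey}; see also \cite{CCDPO,BFOPZ,LWZ}. We include a short version of it.

Fix $(\frac1p,\frac1q)\in\mathcal R(a)$ and bounded, compactly supported $f,g\geq0$. After dilating $\Sigma$ we may assume that $\operatorname{supp}\chi\subset\BB(0,\frac12)$. For a dyadic cube $Q$ of side $\ell(Q)$, set
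\[
\cM_Qf=1_Q\sup_{\ell(Q)\leq t\leq2\ell(Q)}|\cA_tf|.
\]
Then $\cM f=\sup_Q\cM_Qf$, and $\cM_Qf$ depends only on $f1_{3Q}$. Rescaling Proposition \ref{cont} gives
\begin{equation}\label{scaled}
\|\cM_Qu\|_q\lesssim|Q|^{\frac1q}\langle u\rangle_{3Q,p},\qquad\|\cM_Q(u-\tau_hu)\|_q\lesssim\Big(\frac{|h|}{\ell(Q)}\Big)^\eta|Q|^{\frac1q-\frac1p}\|u\|_p.
\end{equation}

\begin{lem}\label{key}
Let $\mathcal Q$ be a finite family of dyadic subcubes of a dyadic cube $Q_0$. There is a family $\mathcal P$ of disjoint dyadic cubes, of total measure at most $|Q_0|/2$, such that the family $\mathcal Q_0$ of those $Q\in\mathcal Q$ not contained in any member of $\mathcal P$ satisfies
\[
\big\langle\max_{Q\in\mathcal Q_0}\cM_Qf,g\big\rangle\lesssim|Q_0|\langle f\rangle_{3Q_0,p}\langle g\rangle_{Q_0,q'}.
\]
\end{lem}

\begin{proof}
Replace $f$ by $f1_{3Q_0}$ and $g$ by $g1_{Q_0}$, and normalize both averages on the right to be $1$. Among the dyadic cubes $P\subset3Q_0$ with $\ell(P)\leq\ell(Q_0)$, let $\mathcal P$ consist of the maximal ones for which $\langle f\rangle_{3P,p}>C_0$ or $\langle g\rangle_{P,q'}>C_0$. For large $C_0$, the Hardy--Littlewood maximal theorem gives $\sum|P|\leq|Q_0|/2$.

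By maximality, $\langle f\rangle_{P,p}\lesssim1$ for $P\in\mathcal P$. Thus
\[
f=f_0+\sum_{P\in\mathcal P}b_P,\qquad b_P=(f-\langle f\rangle_{P,1})1_P,\qquad\|f_0\|_\infty\lesssim1,\quad\|b_P\|_p^p\lesssim|P|.
\]
For $Q\in\mathcal Q_0$, both $\langle f\rangle_{3Q,p}$ and $\langle g\rangle_{Q,q'}$ are at most $C_0$. Write the left side of the desired inequality as $\sum_{Q\in\mathcal Q_0}\langle\cM_Qf,g1_{E_Q}\rangle$, with disjoint sets $E_Q\subset Q$.

First consider those $Q$ for which $3Q$ overlaps some $P\in\mathcal P$ with $\ell(P)\geq\ell(Q)$. Such a cube touches $P$ from outside. The dyadic cubes of side $2^{-k}\ell(P)$ that do so have total measure $O(2^{-k}|P|)$. By \eqref{scaled}, the contribution of all these $Q$ is $\lesssim\sum|Q|\lesssim|Q_0|$.

For the remaining $Q$ we have $f=f_0+\sum_{k\geq1}b_{Q,k}$ on $3Q$. Here $b_{Q,k}$ is the sum of the $b_P$ with $P\subset3Q$ and $\ell(P)=2^{-k}\ell(Q)$. Let $F_{Q,k}$ be the union of these $P$. The function $f_0$ contributes $\lesssim\int g\leq|Q_0|$ in total. Since each $b_P$ has mean zero, with $l=2^{-k}\ell(Q)$ we have
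\[
b_{Q,k}=l^{-d}\int_{[-l,l]^d}(u_h-\tau_hu_h)\,dh,\qquad u_h(x)=\sum_{P\subset F_{Q,k}}b_P(x)1_P(x+h).
\]
As $|u_h|\leq|b_{Q,k}|$ and $p\leq q$, the continuity estimate in \eqref{scaled} gives
\[
\|\cM_Qb_{Q,k}\|_q\lesssim2^{-\eta k}|Q|^{1/q}\big(|F_{Q,k}|/|Q|\big)^{1/p}\lesssim2^{-\eta k}|F_{Q,k}|^{1/q}.
\]
For fixed $k$, each $P$ occurs for at most $3^d$ cubes $Q$. By H\"older's inequality,
\[
\sum_Q\langle\cM_Qb_{Q,k},g1_{E_Q}\rangle\lesssim2^{-\eta k}\Big(\sum_Q|F_{Q,k}|\Big)^{1/q}\|g\|_{q'}\lesssim2^{-\eta k}|Q_0|.
\]
It remains to sum in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The number $\langle\cM f,g\rangle$ is finite. By monotone convergence it is at most $2\langle\max_{Q\in\mathcal Q}\cM_Qf,g\rangle$ for some finite family $\mathcal Q$. Apply Lemma \ref{key} in each maximal cube $Q_0$ of $\mathcal Q$. Then apply it in each $P\in\mathcal P$ that contains a member of $\mathcal Q\setminus\mathcal Q_0$ lying in $Q_0$, and continue in this way. The process stops after finitely many steps. Each cube used keeps at least half of its measure outside the cubes of the next generation. The triples of the cubes used therefore form a sparse family, and this gives the $(p,q')$ sparse bound.

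Finally, let $p(a)<p<\infty$; the case $p=\infty$ is trivial. We check that $\frac1p<\kappa(p,p)$. For $p\leq2$ this inequality says $\frac kp<k-1+\nu_k$ for all $k$, which is our assumption. For $p>2$ it says $\frac{2-k}p<\nu_k$. This holds for $k=1$ by assumption, for $k=2$ because $d\geq3$ gives $\nu_2>0$, and trivially for $k\geq3$.

By continuity there are $p_0<p<q_0$ with $(\frac1{p_0},\frac1{q_0})\in\mathcal R(a)$. If $M_{HL}$ denotes the Hardy--Littlewood maximal operator, the sparse bound gives
\[
\langle\cM f,g\rangle\lesssim\int\big(M_{HL}f^{p_0}\big)^{1/p_0}\big(M_{HL}g^{q_0'}\big)^{1/q_0'}\lesssim\|f\|_p\|g\|_{p'}.
\]
Duality and monotone convergence finish the proof.
\end{proof}

\section{Sharpness of the Bounds}\label{sec:sharp}
The following examples are off-diagonal versions of the standard ones for the model surfaces; compare \cite{NSW,ISS}.

\begin{prop}
Let $2\leq a_1\leq\dots\leq a_{d-1}$ be even. Let $\Sigma$ be the surface \eqref{model}, whose multitype is at most $a$ everywhere, and let $\chi(e_d)>0$. Let $1<p\leq q<\infty$. Suppose that $\tilde\cM:L^p\to L^q$ is bounded, or that $p<q$ and $\cM$ has a $(p,q')$ sparse bound. Then
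\[
\frac1p\leq\frac{k-1}{p'}+\nu_k\left(\frac1{p'}+\frac1q\right),\qquad1\leq k\leq d.
\]
In particular, $\cM$ is unbounded on $L^p$ for $1<p<p(a)$.
\end{prop}

\begin{proof}
Write $y=(y',y'',y_d)\in\R^{k-1}\times\R^{d-k}\times\R$, and let $y_d=1+\varphi(y',y'')$ be the equation of $\Sigma$. For small $\delta$, put $R=\{y'':|y_j|\leq\delta^{1/a_j},\ k\leq j<d\}$. Let $f$ and $g$ be the indicator functions of
\[
\{y:|y'|\leq C\delta,\ y''\in CR,\ |y_d|\leq C\delta\}
\]
and
\[
\{(tu,x'',t+t\varphi(u,0)):|u|\leq c,\ x''\in R,\ 1\leq t\leq2\},
\]
respectively, where $C$ is large and $c$ is small. These sets have measures $\sim\delta^{k+\nu_k}$ and $\sim\delta^{\nu_k}$.

Let $x$ be the point of the second set with parameters $u,x'',t$. Then $f(x-ty)=1$ for all $y\in\Sigma$ with $|y'-u|\leq\delta$ and $y''\in R$. Hence $\tilde\cM f(x)\gtrsim\delta^{k-1+\nu_k}$.

Either hypothesis implies $\langle\tilde\cM f,g\rangle\lesssim\|f\|_p\|g\|_{q'}$. For the sparse hypothesis, note that a cube meeting both sets has side $\gtrsim1$, and that a sparse family contains $O(1)$ such cubes in each dyadic range of side lengths. The factors $|Q|^{1/q-1/p}$ are therefore summable. We obtain
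\[
\delta^{k-1+\nu_k+\nu_k/q}\lesssim\delta^{(k+\nu_k)/p},
\]
and the claim follows on letting $\delta\to0$.
\end{proof}

For $k=1$ and $k=d$, this argument uses only that $\varphi$ is smooth and $|\varphi|\lesssim\sum|y_j|^{a_j}$. By Lemma \ref{schulz} and a linear change of variables, it applies at any point of multitype $a$ where $\chi>0$ and the tangent plane misses the origin. In particular, if $M\leq d$ in Corollary \ref{cor} and $\chi>0$ at some point whose tangent plane misses the origin, then $d/(d-1)$ is the exact critical exponent of $\cM$.

\end{document}
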